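\documentclass{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\O}{\mathbb{O}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cP}{\mathscr{P}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\IC}{\mathcal{IC}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sN}{\mathsf{N}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\Perv}{\mathsf{Perv}}
\newcommand{\Res}{\mathbf{R}}
\newcommand{\Ind}{\mathbf{I}}
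\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\oGr}{\overline{\mathrm{Gr}}{}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\BM}{\mathrm{BM}}
\newcommand{\lmod}{\text{-}\mathrm{mod}}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\eu}{eu}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title[Modular Springer theory for quiver varieties]{Modular Springer theory for quiver varieties: a Ringel dual of the geometric Satake equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

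\begin{abstract}
We describe modular perverse sheaves on the quiver varieties of types $A$, $D$ and $E$ in terms of tilting modules for the corresponding semisimple group, in every characteristic. They form a highest weight category, which is Ringel dual to the analogous category for the symplectic dual slice in the affine Grassmannian. Hyperbolic restriction is adjoint to the tensor product of tilting modules. We also determine the decomposition numbers of these varieties, and show that their integral intersection cohomology stalks have no torsion.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

\subsection{}
The aim of this paper is to extend modular Springer theory from the nilpotent cone of $\GL(n)$ to all of Nakajima's quiver varieties of Dynkin type. The outcome is a geometric model for the modular representation theory of simply laced semisimple groups, related to the geometric Satake equivalence by Ringel duality.

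\subsection{}
Let $\cN$ be the nilpotent cone of $\GL(n)$, and let $\F$ be a finite field of characteristic $\ell$. Achar, Henderson, Juteau and Riche~\cite{ahjr1} analysed the category $\Perv_{\GL(n)}(\cN,\F)$ by means of parabolic induction and restriction. They showed that it has a cuspidal object exactly when $n$ is a power of $\ell$, and obtained a modular generalized Springer correspondence, later extended to other nilpotent cones~\cite{ahjr3}. By a theorem of Mautner~\cite{mautner}, this category is equivalent to the category of modules over a Schur algebra. It is therefore a highest weight category, and it is its own Ringel dual~\cite{donkin-tilting,am}.

The cone $\cN$ is also a conical symplectic singularity, and it is its own \emph{symplectic dual} in the sense of~\cite{blpw}. Braden and Mautner~\cite{bm} suggested that other symplectic singularities should carry highest weight categories of modular perverse sheaves, with symplectic duality corresponding to Ringel duality. They proved this for hypertoric varieties.

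The family of symplectic dual pairs that matters most for algebraic groups consists of the quiver varieties of Dynkin type and the transversal slices in affine Grassmannians~\cite{blpw,bfn}. Modular perverse sheaves on the slices are governed by the geometric Satake equivalence~\cite{mv}. In type $A$ the quiver varieties are themselves such slices~\cite{mvy}. In types $D$ and $E$ we know of no earlier description on the quiver side.

\subsection{}
Let $G$ be a simply connected, simply laced semisimple group, and let $\lambda$ be a dominant weight. The associated affine quiver variety $X$ has symplectic leaves $X_\nu$, indexed by the dominant weights $\nu\le\lambda$. Each smooth quiver variety mapping to $X$ gives rise to a `Springer sheaf'. We study the category $\cP(X,\F)$ of subquotients of direct sums of these sheaves; an intrinsic definition is given in \S\ref{ss:perverse}. If $\ell>\operatorname{rk}(G)+1$, it consists of all perverse sheaves whose composition factors have the form $\IC(X_\nu,\F)$. If $X=\cN$, it equals $\Perv_{\GL(n)}(\cN,\F)$ for every $\ell$.

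Our main result, Theorem~\ref{thm:main}, is an equivalence
\begin{equation}\label{eqn:intro-main}
\cP(X,\F)\;\cong\;\End_G\Bigl(\bigoplus_{\nu\le\lambda}\sT(\nu)\Bigr)\lmod,
\end{equation}
where $\sT(\nu)$ is the indecomposable tilting module of highest weight $\nu$. It holds for every $\ell$, and also with $\ell$-adic integer coefficients. In Theorem~\ref{thm:ringel} we deduce the duality expected by Braden and Mautner, for every quiver variety of Dynkin type and its dual slice.

\subsection{}
It follows that the decomposition numbers of $X$, in the sense of Juteau~\cite{juteau}, are tilting multiplicities:
\begin{equation}\label{eqn:intro-dec}
\bigl[\F\otimes^L_\Z\IC(X_\mu,\Z):\IC(X_\nu,\F)\bigr]=\bigl(\sT(\nu):\sN(\mu)\bigr).
\end{equation}
Here $\sN(\mu)$ is the induced module. By work of Riche and Williamson~\cite{rw}, the right-hand side is computed by $\ell$-Kazhdan--Lusztig polynomials for all $\ell$.

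Along the way we prove that the stalks of $\IC(X_\mu,\Z)$ are torsion-free (Theorem~\ref{thm:stalks}). On the affine Grassmannian the corresponding statement was conjectured in~\cite{mv}. There it holds at good primes~\cite{ar,mr}, but can fail at bad ones~\cite{juteau-gr}. On quiver varieties no prime has to be excluded.

\subsection{}
Each decomposition $\lambda=\lambda'+\lambda''$ defines a hyperbolic restriction functor, which for $X=\cN$ is a parabolic restriction functor of~\cite{ahjr1}. Theorem~\ref{thm:tensor} says that under~\eqref{eqn:intro-main} its left adjoint becomes the tensor product of tilting modules. This determines the cuspidal objects in terms of tilting modules, and explains the powers of $\ell$ found in~\cite{ahjr1}. It also gives a Springer correspondence for the centralizer algebra of any tensor product of minuscule representations.

\subsection{}
In characteristic zero these statements reduce to work of Nakajima~\cite{nak98,nak01,nak-tensor,nak-tensor2} and of Maulik--Okounkov~\cite{mo}. In the modular case we have neither the decomposition theorem nor the Fourier transform used in~\cite{ahjr1,am}. The highest weight structures of~\cite{mv,bm} rest on torus actions with isolated fixed points, and these too are missing: a Kleinian singularity of type $D$ or $E$ has no nontrivial Hamiltonian torus action.

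We use instead the homology of the fibres in \emph{all} degrees. Over $\C$ it is a Demazure module for the affine Lie algebra, by results of Varagnolo, Kodera--Naoi and Fourier--Littelmann~\cite{varagnolo,kn,fl}. Adapting a $K$-theoretic argument of Nakajima, we identify the integral homology with the lattice spanned by Kashiwara's basis of that module~\cite{kashiwara}. Every homology group of a fibre therefore has a Weyl filtration, and this makes the functor $\Hom_G(-,\text{Springer sheaf})$ exact on modules with a Weyl filtration. The link between even stalks and tilting objects was found for the affine Grassmannian in~\cite{jmw}.

We do not treat quivers of infinite type or non-constant local systems on the leaves. We also do not study the compatibility of Theorem~\ref{thm:tensor} with associativity constraints.

\subsection{Organization of the paper}
Section~\ref{sec:background} collects background on perverse sheaves, Schur algebras, quiver varieties and Demazure modules. The main theorems are stated and proved in Section~\ref{sec:main}. Restriction functors are the subject of Section~\ref{sec:tensor}.

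\section{General background}
\label{sec:background}

All varieties are complex and carry the classical topology. Let $\K$ be a finite extension of $\mathbb{Q}_\ell$, with ring of integers $\O$, uniformizer $\varpi$ and residue field $\F$. The letter $\E$ stands for $\O$ or $\F$. Modules over $\E$-algebras are finitely generated.

\subsection{Perverse sheaves and modular reduction}
\label{ss:perverse}

Let $\Perv(Y,\O)$ be the category of algebraically constructible perverse $\O$-sheaves on a variety $Y$, for the perversity denoted $p$ in~\cite[\S2]{juteau}. It is noetherian, with finitely generated $\Hom$ groups. We identify $\Perv(Y,\F)$ with the full subcategory of objects killed by $\varpi$. An object $\cF$ is torsion-free if and only if $\F\otimes^L\cF$ is perverse, and then $\F\otimes^L\cF=\cF/\varpi\cF$. The functor $\cF\mapsto\K\cF:=\K\otimes\cF$ is exact, and $\Hom(\K\cF,\K\cG)=\K\otimes\Hom(\cF,\cG)$.

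Suppose that $Y$ is stratified by finitely many smooth connected subvarieties $j_s:Y_s\hookrightarrow Y$. We write
\[
\Delta(Y_s,\E)={}^p(j_s)_!\,\underline{\E}[\dim Y_s],\qquad \nabla(Y_s,\E)={}^p(j_s)_*\,\underline{\E}[\dim Y_s].
\]
The image of the canonical map between them is $\IC(Y_s,\E)$. The object $\IC(Y_s,\O)$ is torsion-free.

\begin{defn}
Let $\cP(Y,\O)\subset\Perv(Y,\O)$ be the full subcategory of subquotients of finite direct sums of the objects $\IC(Y_s,\O)$. Let $\cP(Y,\F)$ be its full subcategory of objects killed by $\varpi$.
\end{defn}

\begin{lem}\label{lem:recognition}
Let $A$ be an $\O$-algebra which is free of finite rank, and let $\Theta:A\lmod\to\Perv(Y,\O)$ be an exact, fully faithful, $\O$-linear functor. Assume that $\Theta$ takes simple modules to simple objects, and that $\K\Theta(A)$ is a direct sum of objects $\IC(Y_s,\K)$ in which every $s$ occurs. Then $\Theta$ induces equivalences $(\E\otimes A)\lmod\simto\cP(Y,\E)$.
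\end{lem}

\begin{proof}
Put $\cT=\Theta(A)$. We first show that the essential image is closed under subquotients. Given $\cF\subset\Theta(N)$, let $N'=\Hom(\cT,\cF)\subset N$. Then $\Theta(N')\subset\cF$; put $\cG=\cF/\Theta(N')\subset\Theta(N/N')$. Any morphism $\cT\to\cG$ lifts to a morphism $\cT\to\Theta(N)$ with image in $\cF$, and is therefore zero. As $\K\cG$ is a subquotient of a sum of copies of the semisimple object $\K\cT$, we get $\K\cG=0$.

If $\cG\ne0$, the kernel of $\varpi$ on $\cG$ is thus a nonzero subobject of $\Theta(N'')$, for some $N''$ of finite length. It contains the image of a simple module, which is a quotient of $\cT$. This is a contradiction, so $\cF=\Theta(N')$. Closure under quotients follows.

Now $\cT$ and the $\IC(Y_s,\O)$ are torsion-free. Clearing denominators, we see that each $\IC(Y_s,\O)$ embeds in $\cT$, and that $\cT$ embeds in a sum of these objects. So the essential image is $\cP(Y,\O)$. The statement over $\F$ follows.
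\end{proof}

\subsection{Generalized Schur algebras}
\label{ss:schur}

Let $G$ be a split, simply connected, simply laced semisimple group scheme over $\Z$. Let $\fg$ be its complex Lie algebra, with Chevalley generators $e_i,f_i,h_i$ ($i\in I$), simple roots $\alpha_i$ and fundamental weights $\omega_i$. The invariant form is normalized by $(\alpha_i,\alpha_i)=2$. The Kostant form $U_\Z$ is generated by the divided powers $e_i^{(n)}$ and $f_i^{(n)}$. It has an anti-involution $\iota$ exchanging them. We write $M^\iota$ for the right module obtained from a left module $M$ via $\iota$, and $M^*$ for the linear dual of $M^\iota$.

Fix a dominant weight $\lambda$, and let $\Pi$ be the set of dominant weights $\nu\le\lambda$. Let $\sM(\nu)$ be the Weyl module and $\sN(\nu)=\sM(\nu)^*$; the coefficient ring is shown as a subscript when necessary. The \emph{generalized Schur algebra} $S_\Z$ is the image of $U_\Z$ in $\prod_{\nu\in\Pi}\End(\sM_\C(\nu))$. It contains the projectors $1_\mu$ onto the weight spaces. Modules over $S=S_\E=\E\otimes S_\Z$ are the same as $G_\E$-modules whose dominant weights lie in $\Pi$. We use the following facts; see~\cite{donkin-schur,ringel}, \cite[Chapters II.A, II.B, II.E]{jantzen} and~\cite[\S4.1]{rouquier}.

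\begin{enumerate}
\item[(S1)] The algebra $S$ is split quasi-hereditary, with standard modules $\sM(\nu)$ and costandard modules $\sN(\nu)$. Thus it has finite global dimension, and $\Ext^k_S(\sM(\mu),\sN(\nu))$ is $\E$ if $k=0$ and $\mu=\nu$, and is zero otherwise. The class of modules with a Weyl filtration contains the projectives and is closed under kernels of surjections. A vector of weight $\nu$ killed by all $e_i^{(n)}$, $n\ge1$, defines a homomorphism from $\sM(\nu)$.
\item[(S2)] Let $\sT(\nu)$ be the indecomposable tilting module of highest weight $\nu$, and put $\sT=\bigoplus_{\nu\in\Pi}\sT(\nu)$. A module with a Weyl filtration has a finite coresolution by tilting modules in which all kernels have Weyl filtrations.
\item[(S3)] The Ringel dual $R=R_\E=\End_S(\sT)$ is split quasi-hereditary for the opposite order, and $R_\F=\F\otimes R_\O$. Its standard modules are $\Delta_R(\nu)=\Hom_S(\sM(\nu),\sT)$. The functors $\Hom_S(-,\sT)$ and $\Hom_R(-,\sT)$ are inverse exact anti-equivalences between the categories of modules with a standard filtration. The $R$-module $\sT$ is a full tilting module, and $\End_R(\sT)=S$.
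\item[(S4)] Over $\F$, the costandard $R$-modules are $\nabla_R(\nu)=\sM(\nu)^\iota\otimes_S\sT$. This is the linear dual of $\Hom_S(\sT,\sN(\nu))$, and the corresponding higher $\mathrm{Tor}$ groups vanish.
\end{enumerate}

For a $U_\Z$-module $M$ we put $\overline M=M\big/\sum_{i\in I,\,n\ge1}f_i^{(n)}M$.

\begin{lem}\label{lem:criterion}
Let $M$ be an $S_\O$-module such that $\overline M$ is free over $\O$. Then $M$ has a Weyl filtration, in which $\sM(\mu)$ occurs $\operatorname{rk}\overline M_\mu$ times.
\end{lem}

\begin{proof}
Let $\mu$ be a maximal weight of $M$. Then $M_\mu=\overline M_\mu$ is free, and (S1) gives a map $\sM(\mu)\otimes M_\mu\to M$. It is injective over $\K$, hence injective. Its cokernel $M'$ has fewer weights than $M$, and $\overline{M'}=\overline M/\overline M_\mu$. We conclude by induction.
\end{proof}

\subsection{Quiver varieties}
\label{ss:quiver}

Orient the Dynkin diagram; we write $j\to i$ for an arrow and $j\sim i$ for adjacency. Let $\lambda=\sum w_i\omega_i$ and $\mu=\lambda-\sum v_i\alpha_i$, and take vector spaces $V_i$ and $W_i$ of dimensions $v_i$ and $w_i$. A \emph{framed representation} $V$ consists of maps $V_i\to V_j$ for all $i\sim j$ and maps $W_i\to V_i\to W_i$, such that the sequences
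\[
V_i\xrightarrow{\ \sigma_i\ }W_i\oplus\bigoplus_{j\sim i}V_j\xrightarrow{\ \tau_i\ }V_i
\]
are complexes. (The signs in $\tau_i$ are prescribed by the orientation.) It is \emph{stable} if no nonzero invariant graded subspace of $\bigoplus V_i$ is killed by the maps to the $W_i$. In that case each $\sigma_i$ is injective. We put $\kappa_i(V)=\dim\coker\tau_i$.

Let $\fM(\mu)$ be the moduli space of stable framed representations. The corresponding affine quotients embed in one another as $v$ grows, and are eventually constant; call the limit $X=X(\lambda)$. We have projective morphisms $\pi_\mu:\fM(\mu)\to X$. The following results are due to Nakajima, with connectedness also proved in~\cite{cb}. See~\cite[\S5]{nak94}, \cite[\S\S3--5, \S10]{nak98} and \cite[\S2, Theorem 3.3.2, \S5, Theorem 7.3.5]{nak01}.

\begin{enumerate}
\item[(Q1)] The variety $\fM(\mu)$ is nonempty if and only if $\mu$ is a weight of $\sM(\lambda)$. It is then smooth, connected and symplectic, of dimension $d_\mu=(\lambda,\lambda)-(\mu,\mu)$. It is homotopy equivalent to the Lagrangian subvariety $\pi_\mu^{-1}(0)$.
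\item[(Q2)] There is a stratification $X=\bigsqcup_{\nu\in\Pi}X_\nu$, with $\overline{X_\mu}=\bigsqcup_{\nu\ge\mu}X_\nu$. The open subset of $\fM(\mu)$ where all $\kappa_i$ vanish is empty unless $\mu\in\Pi$. In that case it equals $\pi_\mu^{-1}(X_\mu)$ and maps isomorphically to $X_\mu$.
\item[(Q3)] Analytically near $x\in X_\nu$, the map $\pi_\mu$ is the product of $X_\nu$ with the map $\pi_\mu$ for the highest weight $\nu$, taken near $0$. In particular $\pi_\mu^{-1}(x)$ is isomorphic to the central fibre of the latter, and has dimension $\frac12(d_\mu-d_\nu)$ if nonempty.
\item[(Q4)] The integral homology of $\pi_\mu^{-1}(x)$ is free and spanned by algebraic cycles.
\item[(Q5)] Let $\fP_i^{(n)}\subset\fM(\mu+n\alpha_i)\times_X\fM(\mu)$ be the variety of pairs $V^1\subset V^2$, where $V^1$ is obtained by replacing $V_i^2$ with a subspace of codimension $n$ containing the image of $\tau_i$. It is a smooth closed Lagrangian correspondence. Let $p_1,p_2$ be its projections, and let $\cQ$ be the bundle $V_i^2/V_i^1$. Then $p_2$ has image $\{\kappa_i\ge n\}$, and maps $p_1^{-1}\{\kappa_i=0\}=p_2^{-1}\{\kappa_i=n\}$ isomorphically to $\{\kappa_i=n\}$. Over $\{\kappa_i=0\}$, the map $p_1$ is the Grassmann bundle of $n$-planes in a vector bundle of rank $(\mu,\alpha_i)+2n$, with tautological subbundle $\cQ$.
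\end{enumerate}

For framed representations $V^1,V^2$, with framings $W^1,W^2$, consider the virtual vector space
\begin{multline*}
\sE(V^1,V^2)=\sum_{i\sim j}\Hom(V^1_i,V^2_j)\\+\sum_i\bigl(\Hom(W^1_i,V^2_i)+\Hom(V^1_i,W^2_i)-2\Hom(V^1_i,V^2_i)\bigr),
\end{multline*}
where the first sum is over ordered pairs. Its dimension is $(\lambda^1,\lambda^2)-(\mu^1,\mu^2)$. For pairs $V^1\subset V^2$ as in (Q5), the equations $\tau_j\sigma_j=0$ take values in $\bigoplus_j\Hom(V^2_j,V^1_j)$, and stability implies that they are submersive. The variety $\fP_i^{(n)}$ is the free quotient of their solution set by a parabolic subgroup. Hence it represents the moduli functor of such pairs, and in equivariant $K$-theory
\begin{equation}\label{eqn:tangent}
T\fM(\mu)=\sE(V,V),\qquad T\fP_i^{(n)}=\sE(V^2,V^1)-\End(\cQ).
\end{equation}

\subsection{The Springer sheaf}
\label{ss:springer}

For any of our coefficient rings $\Bbbk$, put
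\[
\cS^\mu_\Bbbk=(\pi_\mu)_*\underline{\Bbbk}[d_\mu],\qquad\cS_\Bbbk=\bigoplus_\mu\cS_\Bbbk^\mu,\qquad Z=\bigsqcup_{\mu,\mu'}\fM(\mu)\times_X\fM(\mu').
\]
The maps $\pi_\mu$ are semismall by (Q3). So $\cS$ is perverse and self-dual, and $\cS_\O$ is torsion-free. By the decomposition theorem~\cite{bbd}, $\cS_\K$ is semisimple.

We recall the formalism of~\cite[\S8.6]{cg}, whose proofs apply over $\Z$. The algebra $\bigoplus_k\Hom(\cS,\cS[k])$ is the convolution algebra $\sH^\BM_\bullet(Z)$. Verdier duality corresponds to transposition of correspondences, up to sign. The action on the costalk at $x$ is the convolution action on $\bigoplus_\mu\sH_\bullet(\pi_\mu^{-1}(x))$. By semismallness $\End(\cS_\Z)$ is a sum of top-degree homology groups, so it is a lattice in $\End(\cS_\C)$.

Varagnolo~\cite{varagnolo} constructed an action of the Yangian by convolution. Forgetting equivariance gives a homomorphism $U(\fg[t])\to\sH^\BM_\bullet(Z,\C)$; see also~\cite[\S4]{kn}. Under it $h_i$ acts on $\cS^\mu$ by $(\mu,\alpha_i)$, and on each component
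\begin{equation}\label{eqn:action}
e_it^r\mapsto(-1)^{\sum_{j\to i}v_j}\,c_1(\cQ)^r\cap[\fP_i^{(1)}],\qquad f_it^r\mapsto\pm\,c_1(\cQ)^r\cap[\fP_i^{(1)}].
\end{equation}
For $e_it^r$ the correspondence is read from $V^2$ to $V^1$, and for $f_it^r$ from $V^1$ to $V^2$. (We have normalized the first sign by conjugating with an operator that acts by $\pm1$ on each $\cS^\mu$. Its value matters only in Lemma~\ref{lem:coproduct}.)

The next lemma is a homological counterpart of computations in~\cite[\S12]{nak01}.

\begin{lem}\label{lem:divided}
Let $n=\sum_{r\ge0}n_r$. Let $m$ be the monomial symmetric polynomial in the Chern roots $z_1,\dots,z_n$ of $\cQ$ in which the exponent $r$ occurs $n_r$ times. Then $\prod_r(f_it^r)^{(n_r)}$ maps to $\pm\,m\cap[\fP_i^{(n)}]$ on each component. The same holds with $e_i$ in place of $f_i$.
\end{lem}

\begin{proof}
The scheme-theoretic fibre product of $n$ successive correspondences $\fP_i^{(1)}$ is the bundle $\rho:\mathrm{Fl}(\cQ)\to\fP_i^{(n)}$ of complete flags. Consider Lagrangian correspondences $L_k\subset A_{k-1}\oplus A_k$, $1\le k\le n$, between symplectic vector spaces. The cokernel of the difference map $\bigoplus_kL_k\to\bigoplus_{0<k<n}A_k$ is dual to the space of sequences $(a_k)$ with $(a_{k-1},a_k)\in L_k$ and $a_0=a_n=0$. Applied to tangent spaces, this shows that the excess bundle is the relative cotangent bundle $T^*_\rho$. By~\cite[Theorem 6.3]{fulton}, the product $(f_it^{r_1})\cdots(f_it^{r_n})$ therefore maps to
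\[
\pm\rho_*\bigl(z_1^{r_1}\cdots z_n^{r_n}\,c_{\mathrm{top}}(T^*_\rho)\cap[\mathrm{Fl}(\cQ)]\bigr)=\pm\sum_{s\in\fS_n}z_{s(1)}^{r_1}\cdots z_{s(n)}^{r_n}\cap[\fP_i^{(n)}].
\]
Now divide by $\prod_rn_r!$.
\end{proof}

In particular $U_\Z$ acts on $\cS_\Z$. By (Q1) this action factors through $S_\Z$, and $1_\mu\cS=\cS^\mu$.

\subsection{Demazure modules}

For $\nu$ dominant, the \emph{local Weyl module} $\sW(\nu)$ is the universal finite-dimensional $\fg[t]$-module generated by a vector of weight $\nu$ that is killed by all $e_it^r$ ($r\ge0$) and $h_it^r$ ($r>0$). It is graded by the degree in $t$; write $\sW(\nu)=\bigoplus_{m\ge0}\sW(\nu)^m$.

\begin{lem}\label{lem:demazure}
Assume that $\fg$ is simple. Let $H\subset\sW(\nu)$ be the smallest subgroup that contains the generator and is stable under all $(f_it^r)^{(n)}$. Suppose that $H$ is stable under the $e_i^{(n)}$. Then $\overline H$ is a free abelian group.
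\end{lem}

\begin{proof}
Let $\widehat\fg\supset\fg[t]$ be the untwisted affine Lie algebra, with vertex set $I\cup\{0\}$. We take $e_0=f_\theta t$, where $f_\theta$ is a lowest root vector conjugate to the $\pm f_i$ under the Tits group of $\fg$. Let $\widehat U^+_\Z$ be the ring generated by the $e_j^{(n)}$, $j\in I\cup\{0\}$.

Let $L$ be an integrable highest weight $\widehat\fg$-module. Let $B$ be its canonical basis specialized at $q=1$, with crystal structure $\tilde e_j,\tilde f_j,\varepsilon_j$. For $z$ in the affine Weyl group, let $v_z\in B$ be the corresponding extremal vector. We recall two results from~\cite[\S3.1, Proposition 3.2.3]{kashiwara}.
\begin{enumerate}
\item[(a)] The lattice $\Z B$ is stable under all $e_j^{(n)}$ and $f_j^{(n)}$. For $b\in B$, the vector $f_j^{(n)}b$ involves only elements with $\varepsilon_j\ge n$. If $\varepsilon_j(b)=0$, then $f_j^{(n)}b-\tilde f_j^nb$ involves only elements with $\varepsilon_j>n$.
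\item[(b)] There are finite subsets $B_z\ni v_z$ of $B$, with $B_1=\{v_1\}$, such that $B_z\cup\{0\}$ is stable under the $\tilde e_j$ and $\Z B_z$ is stable under $\widehat U^+_\Z$. If $s_jz<z$, then $\Z B_z$ is stable under the $f_j^{(n)}$, and $B_z$ is the union of the $j$-strings that meet $B_{s_jz}$.
\end{enumerate}
Whenever $\Z B_z$ is stable under the $f_j^{(n)}$, descending induction on $\varepsilon_j$ using (a) gives
\begin{equation}\label{eqn:string}
\sum_{n\ge1}f_j^{(n)}\Z B_z=\sum_{n\ge1}\ \sum_{b\in B_z,\ \varepsilon_j(b)=0}\Z f_j^{(n)}b=\bigoplus_{b\in B_z,\ \varepsilon_j(b)>0}\Z b.
\end{equation}

We claim that $\Z B_z=\widehat U^+_\Z v_z$. Choose $j$ with $s_jz<z$. The group $\widehat U^+_\Z v_z$ contains $v_{s_jz}$, hence $B_{s_jz}$ by induction. It is stable under the $f_j^{(n)}$, because these kill $v_z$. The elements of $B_z$ with $\varepsilon_j=0$ lie in $B_{s_jz}$, so the claim follows from~\eqref{eqn:string}.

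By~\cite[Theorem A]{fl}, we can choose $L$ of level one and an element $y$ such that $\C B_y$ is a $\fg[t]$-submodule isomorphic to $\sW(\nu)$, with $v_y$ of weight $w_0\nu$. Normalize the isomorphism so that the generator is conjugate to $v_y$ under the Tits group of $\fg$. Each $f_it^r$ is conjugate, under the Tits group of $\widehat\fg$ and up to sign, to a Chevalley generator. So its divided powers preserve $\Z B$, and $H\subset\Z B\cap\C B_y=\Z B_y$.

Conversely, $H$ is stable under $U_\Z$, hence under the Tits group of $\fg$. It therefore contains $v_y$ and is stable under the $e_0^{(n)}$. Thus $H\supset\widehat U^+_\Z v_y=\Z B_y$. Finally, \eqref{eqn:string} shows that $\overline H$ is free on the set of $b\in B_y$ with $\varepsilon_i(b)=0$ for all $i\in I$.
\end{proof}

\section{Perverse sheaves on quiver varieties}
\label{sec:main}

\subsection{Statements of the main results}

We begin with the stalks.

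\begin{thm}\label{thm:stalks}
For $\mu\in\Pi$ we have
\[
\Delta(X_\mu,\O)\cong\IC(X_\mu,\O),\qquad\F\otimes^L\IC(X_\mu,\O)\cong\Delta(X_\mu,\F).
\]
For $x\in X_\nu$, the group $\sH^k(\IC(X_\mu,\O)_x)$ vanishes unless $k=-d_\nu-2m$ with $m\ge0$. In that case it is free of rank $[\sW(\nu)^m:\sM_\C(\mu)]$.
\end{thm}

As $\ell$ is arbitrary, it follows that the stalks of $\IC(X_\mu,\Z)$ are torsion-free.

Let $\cG$ be a perverse sheaf with an action of $S$, and let $M$ be an $S$-module. We define the perverse sheaf $\Hom_S(M,\cG)$ by
\[
\Hom(\cF,\Hom_S(M,\cG))=\Hom_S(M,\Hom(\cF,\cG)).
\]
It is the kernel of the map $\cG^{\oplus a}\to\cG^{\oplus b}$ given by a presentation of $M$. We put
\[
\Psi(M)=\Hom_S(M,\cS).
\]

\begin{thm}\label{thm:main}
Let $\E$ be $\O$ or $\F$.
\begin{enumerate}
\item The object $\Psi(\sT)$ is a projective generator of $\cP(X,\E)$, and it defines an equivalence
\[
\cP(X,\E)\simto\End_{G_\E}(\sT)\lmod.
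\]
In particular $\cP(X,\E)$ is a highest weight category. Its standard objects are the $\Delta(X_\nu,\E)$.
\item The functor $\Psi$ is an exact anti-equivalence from $S$-modules with a Weyl filtration to objects of $\cP(X,\E)$ with a standard filtration, with inverse $\Hom(-,\cS)$. It takes $\sM(\nu)$ to $\Delta(X_\nu,\E)$, and $\sT(\nu)$ to the projective cover of $\IC(X_\nu,\F)$.
\item The Springer sheaf $\cS$ is a full tilting object, and $S\simto\End(\cS)$. The objects of $\cP(X,\E)$ are the subquotients of finite direct sums of copies of $\cS$.
\end{enumerate}
\end{thm}

These two theorems give~\eqref{eqn:intro-dec}, because
\[
[\Delta(X_\mu,\F):\IC(X_\nu,\F)]=\dim\Hom_S(\sM_\F(\mu),\sT_\F(\nu))=(\sT(\nu):\sN(\mu)).
\]

Now fix $\mu\in\Pi$. The closure $\overline{X_\mu}$ is the affine quiver variety usually denoted $\fM_0(v,w)$. Its symplectic dual is defined as follows. Let $\Gr$ be the affine Grassmannian of the complex dual group $G^\vee$, with $G^\vee[[t]]$-orbits $\Gr^\nu$. Let $\Gr_\mu$ be the orbit of $t^\mu$ under the kernel of $G^\vee[t^{-1}]\to G^\vee$. Then $\oGr^\lambda_\mu=\oGr^\lambda\cap\Gr_\mu$ is a transversal slice to $\Gr^\mu$ in $\oGr^\lambda$. Its symplectic leaves are the smooth connected varieties $\Gr^\nu_\mu=\Gr^\nu\cap\Gr_\mu$, for $\nu$ dominant with $\mu\le\nu\le\lambda$; see~\cite[\S2]{kwwy}.

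\begin{thm}\label{thm:ringel}
For all dominant weights $\mu\le\lambda$, the categories $\cP(\overline{X_\mu},\E)$ and $\cP(\oGr^\lambda_\mu,\E)$ are highest weight categories, and they are Ringel dual to each other.
\end{thm}

\begin{rmk}
Let $\fg$ be simple, let $\lambda$ be the highest root, and let $\mu=0$. The two varieties are then a Kleinian singularity and the closure of the minimal nilpotent orbit of the same type. Juteau~\cite{juteau} computed their decomposition numbers separately, and obtained the same answer. Theorem~\ref{thm:ringel} accounts for this coincidence.
\end{rmk}

Finally we compare $\cP(X,\F)$ with more familiar categories.

\begin{prop}\label{prop:serre}
Let $K\subset\prod_i\GL(W_i)$ be a connected closed subgroup. Assume that on each $X_\nu$ the constant local system $\underline\F$ has no nontrivial $K$-equivariant self-extension. Then $\cP(X,\F)$ consists of all $K$-equivariant perverse sheaves whose composition factors have the form $\IC(X_\nu,\F)$. The assumption holds for $K=\{1\}$ if $\ell>|I|+1$.
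\end{prop}

For $G=\SL(n)$ and $\lambda=n\omega_1$ we have $X=\cN$; see~\cite[\S7]{nak94}. Here $\Pi$ is the set of partitions of $n$, and $X_\nu$ is the orbit whose Jordan type is the transpose of $\nu$. Equivariant local systems on the orbits are constant, so $\cP(\cN,\F)=\Perv_{\GL(n)}(\cN,\F)$.

\subsection{Homology of the fibres}

Fix $x\in X_\nu$. Put $F_\mu=\pi_\mu^{-1}(x)$, and
\[
H^m=\bigoplus_\mu\sH_{d_\mu-d_\nu-2m}(F_\mu,\Z),\qquad H=\bigoplus_{m\ge0}H^m.
\]
By (Q3) and (Q4), the costalk of $\cS_\Z$ at $x$ has cohomology $H^m$ in degree $d_\nu+2m$, and none in other degrees. The fibre $F_\nu$ is a point, whose class we denote by $[x]\in H^0$. All other weights of $H$ are smaller than $\nu$.

\begin{prop}\label{prop:fibres}
Each $\overline{H^m}$ is a free abelian group, and $\overline{H^0}=\Z[x]$.
\end{prop}

\begin{proof}
By the K\"unneth formula we may assume that $\fg$ is simple. By Lemma~\ref{lem:divided}, $H$ is stable under the $e_i^{(n)}$ and the $(f_it^r)^{(n)}$. We claim that $[x]$ generates $H$ under the latter operators. The argument follows the one given for $K$-theory in~\cite[\S12.3]{nak01}.

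Let $H'$ be the subgroup so generated. Take $\mu<\nu$, and assume that $H'$ contains all weight spaces of weight larger than $\mu$. Monomial symmetric polynomials span all symmetric polynomials over $\Z$. So by Lemma~\ref{lem:divided}, $H'$ contains every class
\begin{equation}\label{eqn:classes}
(p_2)_*\bigl(g\cap p_1^!a\bigr),\qquad a\in\sH_\bullet(F_{\mu+n\alpha_i},\Z),\quad n\ge1,
\end{equation}
where $g$ is an integral polynomial in the Chern classes of $\cQ$ and $p_1^!$ is the refined pull-back.

We show by descending induction on $n\ge1$ that $H'$ contains the class of every algebraic cycle $c$ on $F_\mu\cap\{\kappa_i\ge n\}$. By (Q5), the open subset $F_\mu\cap\{\kappa_i=n\}$ is a Grassmann bundle over the open subset $\{\kappa_i=0\}$ of $F_{\mu+n\alpha_i}$. In its Chow group, the restriction of $c$ is therefore a sum of terms $g\cap p_1^*a^\circ$, with $a^\circ$ a cycle on the base~\cite[\S14.6]{fulton}. Let $a$ be the closure of $a^\circ$, and subtract from $c$ the corresponding classes~\eqref{eqn:classes}. The difference is rationally equivalent to a cycle on $F_\mu\cap\{\kappa_i\ge n+1\}$, which completes the induction.

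By (Q2), every irreducible subvariety of $F_\mu$ lies in $\{\kappa_i\ge1\}$ for some $i$. So the claim follows from (Q4).

The operator $(f_it^r)^{(n)}$ maps $H^m$ to $H^{m+rn}$. Hence $H^0$ is generated from $[x]$ by the $f_i^{(n)}$, and $\overline{H^0}=\Z[x]$. For reasons of weight and degree, $[x]$ satisfies the defining relations of $\sW(\nu)$. We obtain a graded surjection
\begin{equation}\label{eqn:local-weyl}
\sW(\nu)\to\C\otimes H.
\end{equation}
By~\cite[\S4]{kn}, the total complex homology of the central fibres for the highest weight $\nu$ is isomorphic to $\sW(\nu)$. By (Q3) the two sides of~\eqref{eqn:local-weyl} thus have the same dimension, so this map is an isomorphism. Now Lemma~\ref{lem:demazure} shows that $\overline H=\bigoplus_m\overline{H^m}$ is free.
\end{proof}

Let $\cG\in\Perv(X,\E)$ carry an action of $S$. We call $\cG$ \emph{good} if the following conditions hold for all $\nu\in\Pi$ and $x\in X_\nu$:
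\begin{itemize}
\item the restriction of $1_\nu\cG$ to $X_\nu$ is $\underline\E[d_\nu]$;
\item $\sH^k(\cG_x)=0$ unless $k=-d_\nu-2m$ with $m\ge0$;
\item $\sH^{-d_\nu}(\cG_x)\cong\sN(\nu)$, and for $m>0$ the module $\sH^{-d_\nu-2m}(\cG_x)$ is filtered by modules $\sN(\mu)$ with $\mu<\nu$.
\end{itemize}

\begin{cor}\label{cor:good}
The object $\cS_\E$ is good. So is its Verdier dual $\bD\cS_\E$, on which $u\in S$ acts by $\bD(\iota(u))$.
\end{cor}

\begin{proof}
By Proposition~\ref{prop:fibres} and Lemma~\ref{lem:criterion}, we have $\E\otimes H^0\cong\sM(\nu)$, and for $m>0$ the module $\E\otimes H^m$ is filtered by modules $\sM(\mu)$ with $\mu<\nu$. The stalk cohomology modules of $\bD\cS$ are the $(\E\otimes H^m)^*$, so $\bD\cS$ is good.

Under the self-duality of $\cS$, the operator $\bD(e_i^{(n)})$ agrees with $f_i^{(n)}$ up to a sign on each $\cS^\mu$, by Lemma~\ref{lem:divided}. So $\sH^{-d_\nu-2m}((\cS_\O)_x)^*$ is the $\O$-module $\O\otimes H^m$, with the action of $f_i^{(n)}$ changed by a sign on each weight space. Such a change does not affect the quotient $\O\otimes\overline{H^m}$, and Lemma~\ref{lem:criterion} applies again.
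\end{proof}

\subsection{Proof of Theorem~\ref{thm:stalks}}

\begin{prop}\label{prop:exact}
Let $\cG$ be good.
\begin{enumerate}
\item The functor $\Hom_S(-,\cG)$ is exact on modules with a Weyl filtration. For such a module $M$, the natural map
\[
\sH^k(\Hom_S(M,\cG)_x)\to\Hom_S(M,\sH^k(\cG_x))
\]
is an isomorphism for all $x$ and $k$.
\item We have $\Hom_S(\sM(\mu),\cG)\cong\Delta(X_\mu,\E)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $0\to M_1\to M_2\to M_3\to0$ be an exact sequence of modules with Weyl filtrations, and suppose that the stalk formula holds for $M_1$ and $M_2$. Form a distinguished triangle
\[
\cF\to\Hom_S(M_2,\cG)\to\Hom_S(M_1,\cG)\xrightarrow{+1}.
\]
Then $\cF\in{}^pD^{\ge0}$. By (S1) we have $\Ext^1_S(M_3,\sH^k(\cG_x))=0$. So the second arrow is surjective on stalk cohomology, and $\sH^k(\cF_x)=\Hom_S(M_3,\sH^k(\cG_x))$. In particular $\cF\in{}^pD^{\le0}$. Thus $\cF$ is perverse, and the second arrow is an epimorphism with kernel $\cF=\Hom_S(M_3,\cG)$. This proves exactness for the given sequence, and the stalk formula for $M_3$.

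The stalk formula is clear for projective modules. By (S1) and induction on the projective dimension, it holds for every module with a Weyl filtration. Exactness then follows in general.

(2) Put $\cF=\Hom_S(\sM(\mu),\cG)$. This is a subobject of $1_\mu\cG$, since $\sM(\mu)$ is a quotient of $S1_\mu$. By (1), $\cF$ is supported on $\overline{X_\mu}$ and agrees with $1_\mu\cG$ on $X_\mu$. Moreover its stalks on $X_\nu$, for $\nu>\mu$, lie in degrees at most $-d_\nu-2$. So the cone of $(j_\mu)_!\underline\E[d_\mu]\to\cF$ lies in ${}^pD^{\le-2}$, and taking ${}^p\sH^0$ gives the result.
\end{proof}

We apply this to $\cG=\cS_\O$, and obtain $\Delta(X_\mu,\O)\cong\Psi(\sM(\mu))\subset\cS^\mu_\O$. This object is torsion-free. After extension to $\K$ it is semisimple, with no quotient supported on the boundary of $X_\mu$, so it becomes $\IC(X_\mu,\K)$. Hence the kernel of $\Delta(X_\mu,\O)\to\IC(X_\mu,\O)$ is torsion, and therefore zero.

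The description of the stalks follows from Proposition~\ref{prop:exact}(1) and~\eqref{eqn:local-weyl}. As the stalks are free, those of the perverse sheaf $\F\otimes^L\IC(X_\mu,\O)$ on $X_\nu$, $\nu>\mu$, again lie in degrees at most $-d_\nu-2$. So this sheaf is $\Delta(X_\mu,\F)$. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

In this subsection, objects without a subscript are taken over $\O$. The perverse sheaf $\cT=\Psi(\sT)$ is torsion-free, since it embeds in a sum of copies of $\cS$. It has a right action of $R$, which gives a right exact functor
\[
\Theta=\cT\otimes_R-\;:\;R\lmod\to\Perv(X,\O),
\]
left adjoint to $\Hom(\cT,-)$. Call an $R$-module \emph{acyclic} if the higher left derived functors $L_k\Theta$ vanish on it.

\begin{lem}\label{lem:acyclic}
\begin{enumerate}
\item If $M$ has a Weyl filtration, then $\Hom_S(M,\sT)$ is acyclic, and $\Theta(\Hom_S(M,\sT))\cong\Psi(M)$ naturally in $M$.
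\item The standard and costandard $R_\F$-modules with label $\mu$ are acyclic. Their images are $\Delta(X_\mu,\F)$ and $\nabla(X_\mu,\F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) There is a natural map $\Theta(\Hom_S(M,\sT))\to\Psi(M)$, and it is an isomorphism when $M$ is tilting. Let $M\to T^\bullet$ be a coresolution as in (S2). Then $\Hom_S(T^\bullet,\sT)$ is a projective resolution of $\Hom_S(M,\sT)$. Its image under $\Theta$ is $\Psi(T^\bullet)$, which resolves $\Psi(M)$ by Proposition~\ref{prop:exact}.

(2) If $N$ is torsion-free and acyclic and $\Theta(N)$ is torsion-free, then $N/\varpi N$ is acyclic, with image $\F\otimes^L\Theta(N)$. Together with (1) and Theorem~\ref{thm:stalks}, this settles the case of standard modules. Taking $M=S$ in (1), we see in the same way that $\sT_\F$ is acyclic, and that
\begin{equation}\label{eqn:theta-T}
\Theta(\sT_\E)\cong\cS_\E
\end{equation}
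compatibly with the actions of $S$.

Let $P_\bullet$ be a finite projective resolution of $\sM_\F(\mu)$ over $S_\F$. By (S4), the complex $P_\bullet^\iota\otimes_S\sT_\F$ resolves $\nabla_R(\mu)$, and its terms are acyclic. So $L\Theta(\nabla_R(\mu))$ is computed by the complex of perverse sheaves $P^\iota_\bullet\otimes_S\cS_\F$. The Verdier dual of this complex is $\Hom_S(P_\bullet,\bD\cS_\F)$, which resolves $\Delta(X_\mu,\F)$ by Corollary~\ref{cor:good} and Proposition~\ref{prop:exact}.
\end{proof}

\begin{lem}\label{lem:theta-exact}
The functor $\Theta$ is exact. It takes the simple module $L_R(\mu)$ to $\IC(X_\mu,\F)$.
\end{lem}

\begin{proof}
Injective $R_\F$-modules have costandard filtrations, so they are acyclic. Every $R_\F$-module has a finite injective coresolution, and is therefore acyclic by dimension shifting. Hence so is every module of finite length. If $N$ is torsion-free and $k>0$, it follows that $\varpi$ acts surjectively on $L_k\Theta(N)$. By noetherianity it acts invertibly, so the stalks of this object vanish by Nakayama's lemma. Thus all modules are acyclic.

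The module $L_R(\mu)$ is the image of a map from the standard to the costandard $R_\F$-module with label $\mu$. By Lemma~\ref{lem:acyclic}, $\Theta(L_R(\mu))$ is therefore $0$ or $\IC(X_\mu,\F)$. The other composition factors of the standard module have labels $\nu>\mu$, so their images vanish on $X_\mu$. Hence $\Theta(L_R(\mu))\neq0$.
\end{proof}

\begin{lem}
The functor $\Theta$ is fully faithful.
\end{lem}

\begin{proof}
We must show that the unit $\eta_N:N\to\Hom(\cT,\Theta(N))$ is bijective. The class of modules with this property is closed under extensions and kernels. By Lemma~\ref{lem:theta-exact}, $\eta_N$ is injective when $N$ has finite length.

Let $N=\nabla_R(\mu)$ and $x\in X_\mu$. By adjunction, the target of $\eta_N$ is the space of morphisms $j_\mu^*\cT\to\underline\F[d_\mu]$. It embeds in $\Hom_\O(\sH^{-d_\mu}(\cT_x),\F)$. By Proposition~\ref{prop:exact} we have $\sH^{-d_\mu}(\cT_x)=\Hom_S(\sT,\sN(\mu))$, which is free of rank $\dim N$. So $\eta_N$ is bijective. The same follows successively for injective $R_\F$-modules, for all $R_\F$-modules, and for all modules of finite length.

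If $N$ is torsion-free, the composite
\[
N/\varpi N\to\Hom(\cT,\Theta(N))/\varpi\hookrightarrow\Hom(\cT,\Theta(N/\varpi N))
\]
is bijective. So $\eta_N$ is a map of free $\O$-modules of finite rank that is bijective modulo $\varpi$, and hence it is bijective. An arbitrary module is an extension of a torsion-free module by a module of finite length.
\end{proof}

The object $\K\cT$ is semisimple, because it embeds in a sum of copies of $\cS_\K$. It is filtered by the $\IC(X_\mu,\K)$, and each of them occurs. So Lemma~\ref{lem:recognition} shows that $\Theta$ gives equivalences $R_\E\lmod\simto\cP(X,\E)$. By exactness and~\eqref{eqn:theta-T}, we have $\Psi\cong\Theta\circ\Hom_S(-,\sT_\E)$ over both $\O$ and $\F$. All assertions of the theorem except the last now follow from (S3) and Lemmas~\ref{lem:acyclic} and~\ref{lem:theta-exact}. The last holds because the projective generator $\Psi(\sT_\E)$ embeds in a sum of copies of $\cS_\E$. \qed

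\subsection{Proof of Theorem~\ref{thm:ringel}}

Put $\Pi_\mu=\{\nu\in\Pi\mid\nu\ge\mu\}$ and $\epsilon=\sum_{\nu\in\Pi_\mu}1_\nu\in S$. A simple $S$-module is killed by $\epsilon$ if and only if its highest weight is not in $\Pi_\mu$. So the indecomposable summands of $S\epsilon$ are exactly the indecomposable projective modules with labels in $\Pi_\mu$.

The set $\Pi_\mu$ is an ideal for the order attached to $R$. Let $R_\mu$ be the corresponding quotient of $R_\O$. It is split quasi-hereditary, with standard modules $\Delta_R(\nu)$ for $\nu\in\Pi_\mu$. Applying Lemma~\ref{lem:recognition} to the restriction of $\Theta$, we get
\[
\cP(\overline{X_\mu},\E)\cong(\E\otimes R_\mu)\lmod.
\]
By (S3), $\Hom_S(S\epsilon,\sT)$ is a full tilting object of this category, with endomorphism algebra $\epsilon S\epsilon$. This algebra is isomorphic to its opposite via $\iota$. So the Ringel dual of $\cP(\overline{X_\mu},\E)$ is $\epsilon S\epsilon\lmod$. It remains to identify the latter category with $\cP(\oGr^\lambda_\mu,\E)$.

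Let $K$ be a quotient of finite type of $G^\vee[[t]]$ through which it acts on $\oGr^\lambda$. The geometric Satake equivalence~\cite{mv} identifies $\Perv_K(\oGr^\lambda,\O)$ with $S_\O\lmod$. By the description of the weight functors in~\cite[\S3]{mv}, the support of the sheaf attached to $M$ is the union of the $\oGr^\nu$ over the dominant weights $\nu$ of $M$. So this sheaf vanishes on the open set $\Omega=\bigcup_{\nu\in\Pi_\mu}\Gr^\nu$ if and only if $\epsilon M=0$. Passing to Serre quotients gives $\Perv_K(\Omega,\O)\cong\epsilon S_\O\epsilon\lmod$.

By transversality, the action map $a:K\times\oGr^\lambda_\mu\to\Omega$ is smooth and surjective. Its fibre over a point of $\Gr^\nu$ is a torsor over $\Gr^\nu_\mu$ for the stabilizer of that point, and so is connected. The projection $\mathrm{pr}:K\times\oGr^\lambda_\mu\to\oGr^\lambda_\mu$ has the same properties. Up to shift, pull-back along such a map is exact and fully faithful on perverse sheaves, and commutes with intermediate extension; see~\cite[\S4.2]{bbd} and~\cite[\S3.6]{achar}.

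For equivariant $\cF$ we have $a^*\cF\cong\mathrm{pr}^*(\cF|_{\oGr^\lambda_\mu})$. Shifted restriction is therefore an exact, fully faithful functor
\[
\epsilon S_\O\epsilon\lmod\cong\Perv_K(\Omega,\O)\to\Perv(\oGr^\lambda_\mu,\O).
\]
It takes $\IC(\Gr^\nu,\F)$ to $\IC(\Gr^\nu_\mu,\F)$, and likewise over $\K$, where the source is semisimple. A final application of Lemma~\ref{lem:recognition} completes the proof. \qed

\subsection{Proof of Proposition~\ref{prop:serre}}

Let $\cC$ be the category described in the statement. As $K$ is connected, equivariant perverse sheaves form a full subcategory closed under subquotients. So $\cP(X,\F)\subset\cC$ by Theorem~\ref{thm:main}(3).

Every extension of $\Delta(X_\mu,\F)$ by $\nabla(X_\nu,\F)$ in $\cC$ splits. Indeed, one of $X_\mu$ and $X_\nu$ is open in its support. The extension splits over that stratum, trivially if $\mu\ne\nu$ and by assumption if $\mu=\nu$. The splitting extends by adjunction. Hence $\Ext^1_\cC(\cT,\nabla(X_\nu,\F))=0$ for $\cT=\Psi(\sT_\F)$.

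Let $0\to\IC(X_\nu,\F)\to\cF\to\cT\to0$ be exact in $\cC$. Its push-out along $\IC(X_\nu,\F)\hookrightarrow\nabla(X_\nu,\F)$ splits, so $\cF$ embeds in $\nabla(X_\nu,\F)\oplus\cT$. Thus $\cF$ lies in $\cP(X,\F)$, and the sequence splits. It follows that $\cT$ is a projective generator of $\cC$, whence $\cC=\cP(X,\F)$.

It remains to show that $\sH^1(X_\mu,\F)=0$ when $\ell>|I|+1$. By (Q5), the subset $\{\kappa_i=n\}$ of $\fM(\mu)$ is empty, or irreducible of codimension $n(n+(\mu,\alpha_i))$. So the divisorial components of $\fM(\mu)\smallsetminus X_\mu$ are the closures $D_i$ of the sets $\{\kappa_i=1\}$, for $i$ in a subset $J\subset I$ on which $(\mu,\alpha_i)=0$. Since $\sH^1(\fM(\mu),\F)=0$, it suffices to show that the classes $[D_i]$ are independent in $\sH^2(\fM(\mu),\F)$.

For $i\in J$, the map $\coker\sigma_i\to V_i$ induced by $\tau_i$ is a map between bundles of equal rank. Its determinant vanishes exactly where $\kappa_i>0$. Hence $2c_1(V_i)-\sum_{k\sim i}c_1(V_k)$ is a multiple of $[D_i]$. For $j\in J$, (Q5) provides a projective line on which $V_j$ has degree $-1$ and the other $V_k$ are trivial. The above class has degree $-(\alpha_i,\alpha_j)$ on this line. The Cartan matrix of $J$ is invertible modulo $\ell$, so we are done. \qed

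\section{Restriction and tensor products}
\label{sec:tensor}

\subsection{Notation and statement of the result}

Let $\lambda=\lambda'+\lambda''$ with $\lambda'$ and $\lambda''$ dominant, and decompose $W_i=W_i'\oplus W_i''$ accordingly. Objects attached to $\lambda'$ and $\lambda''$ are marked with primes. Let $A=\C^\times$ act with weight $0$ on $W'$ and weight $1$ on $W''$. Taking direct sums identifies $\fM(\mu)^A$ with
\[
\bigsqcup_{\mu'+\mu''=\mu}\fM'(\mu')\times\fM''(\mu'');
\]
see~\cite[\S3]{nak-tensor}. By~\eqref{eqn:tangent}, the normal bundle of such a component has weights $1$ and $-1$, each with multiplicity
\[
n(\mu',\mu'')=(\lambda',\lambda'')-(\mu',\mu'')=\tfrac12(d_\mu-d_{\mu'}-d_{\mu''}).
\]
So the attracting set of the component is an affine bundle of rank $n(\mu',\mu'')$ over it.

The induced map $X'\times X''\to X^A$ is proper and surjective, because the $\pi_\mu$ are projective. It is injective, because a point of $X$ is determined by the maps $W_i\to W_j$ obtained by composing along paths. We use this homeomorphism to identify the two spaces. Note that $X'\times X''$ is the quiver variety for $G\times G$ and $(\lambda',\lambda'')$, so Theorem~\ref{thm:main} applies to it.

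Let $i:X^+\hookrightarrow X$ be the attracting set, and let $p:X^+\to X^A$ be the limit map. We define
\[
\Res=p_!\circ i^*.
\]
For $X=\cN$, this is the functor ${}'\Res$ of~\cite[\S2.1]{ahjr1} for a maximal parabolic subgroup.

\begin{thm}\label{thm:tensor}
The functor $\Res$ restricts to an exact functor $\cP(X,\F)\to\cP(X'\times X'',\F)$, which has a left adjoint $\Ind$. For tilting modules $T'$ over $S'_\F$ and $T''$ over $S''_\F$, there is a natural isomorphism
\[
\Ind\bigl(\Psi'(T')\boxtimes\Psi''(T'')\bigr)\cong\Psi(T'\otimes T'').
\]
\end{thm}

Following~\cite{ahjr1}, we call a simple object \emph{cuspidal} if it is killed by $\Res$ whenever $\lambda'$ and $\lambda''$ are both nonzero. Theorems~\ref{thm:main} and~\ref{thm:tensor} immediately give the following.

\begin{cor}\label{cor:springer}
\begin{enumerate}
\item The multiplicity of $\IC(X'_{\nu'},\F)\boxtimes\IC(X''_{\nu''},\F)$ in $\Res(\IC(X_\nu,\F))$ equals the multiplicity of $\sT_\F(\nu)$ as a summand of $\sT_\F(\nu')\otimes\sT_\F(\nu'')$. So $\IC(X_\nu,\F)$ is cuspidal if and only if $\sT_\F(\nu)$ is a summand of no such product with $\lambda',\lambda''\neq0$.
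\item Let $\lambda=\lambda_1+\dots+\lambda_r$ be a sum of minuscule fundamental weights, so that each $X(\lambda_k)$ is a point. Put $T=\bigotimes_k\sM_\F(\lambda_k)$. Then the iterated induction of the constant sheaves on these points is the projective object $\Psi(T)$. The functor $\Hom(\Psi(T),-)$ gives a bijection between the isomorphism classes of simple quotients of $\Psi(T)$ and those of simple $\End_G(T)$-modules.
\end{enumerate}
\end{cor}

\begin{rmk}
Take $G=\SL(n)$ and $\lambda=n\omega_1$. Then $\End_G(T)=\F[\fS_n]$, and part (2) is a form of the modular Springer correspondence for $\GL(n)$. Part (1) recovers~\cite[Theorem 3.1]{ahjr1}, as follows.

If the partition $\nu$ has at least two columns, we can write $\nu=\nu'+\nu''$ nontrivially, and $\sT(\nu)$ is a summand of $\sT(\nu')\otimes\sT(\nu'')$. If $\nu=(1^n)$, then $\sT(\nu)$ is trivial. By the argument of~\cite{bc}, it is a summand of $\sT(\nu')\otimes\sT(\nu'')$ exactly when the two factors are dual to each other and of dimension prime to $\ell$. As $|\nu'|+|\nu''|=n$, being dual forces them to be exterior powers of the natural module. So there is a cuspidal object if and only if $\ell$ divides $\binom nk$ for $0<k<n$, that is, if and only if $n$ is a power of $\ell$.
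\end{rmk}

\subsection{Preliminary results}

\begin{lem}\label{lem:res-exact}
For $\cF\in\cP(X,\F)$, the complex $\Res(\cF)$ is perverse.
\end{lem}

\begin{proof}
Let $z\in X'_{\nu'}\times X''_{\nu''}$, and regard $X_\mu$ as an open subset of $\fM(\mu)$. By properness, each point of $p^{-1}(z)\cap X_\mu$ has a limit in $\fM(\mu)$, and this limit lies over $z$. By (Q3), the dimension of $p^{-1}(z)\cap X_\mu$ is therefore at most
\[
n(\mu',\mu'')+\tfrac12(d_{\mu'}-d_{\nu'})+\tfrac12(d_{\mu''}-d_{\nu''})=\tfrac12(d_\mu-d_{\nu'}-d_{\nu''}).
\]
The stalks of $\cF$ on $X_\mu$ lie in degrees at most $-d_\mu$. So $\Res(\cF)_z$ lies in degrees at most $-d_{\nu'}-d_{\nu''}$, and $\Res(\cF)\in{}^pD^{\le0}$.

By Theorem~\ref{thm:main}(3), the category $\cP(X,\F)$ consists of equivariant objects and is stable under $\bD$. By Braden's theorem~\cite{braden}, $\bD\Res(\cF)$ is obtained from $\bD\cF$ by the same construction for the inverse action of $A$. Hence it also lies in ${}^pD^{\le0}$.
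\end{proof}

The next lemma is an integral version of results of~\cite{nak-tensor2,mo}. The isomorphism in it plays the role of the inverse of the stable envelope.

\begin{lem}\label{lem:coproduct}
There is an isomorphism $\Res(\cS_\E)\cong\cS'_\E\boxtimes\cS''_\E$ which commutes with $U_\Z$, acting on the right-hand side through the coproduct.
\end{lem}

\begin{proof}
It suffices to treat $\E=\O$. Write $\cS^{\mu',\mu''}=(\cS')^{\mu'}\boxtimes(\cS'')^{\mu''}$. The variety $\pi_\mu^{-1}(X^+)$ has a filtration by open subsets whose successive differences are the attracting sets of the fixed components. By base change, $\Res(\cS^\mu)$ is thus perverse, and has a filtration with subquotients $\cS^{\mu',\mu''}$.

Write $\sH^\bullet_A(\mathrm{pt},\O)=\O[u]$. For perverse sheaves $\cF$ and $\cG$ on $X^A$, an $A$-equivariant morphism $\cF\to\cG[2n]$ is a sum $\sum_{m\ge0}\phi_mu^{n-m}$ with $\phi_m\in\Hom(\cF,\cG[2m])$. We call $\phi_0$ its \emph{leading coefficient}. Taking leading coefficients is compatible with composition, also after inverting $u$.

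Restriction to fixed points defines an equivariant morphism
\[
\mathrm{res}:\cS\to\bigoplus_{\mu',\mu''}\cS^{\mu',\mu''}[2n(\mu',\mu'')].
\]
Let $\gamma:\Res(\cS)\to\cS'\boxtimes\cS''$ be formed from the leading coefficients of the components of $\Res(\mathrm{res})$. It is triangular with respect to the above filtration. Its diagonal entries are the leading coefficients of the Euler classes of the attracting bundles, and these equal $1$. So $\gamma$ is an isomorphism.

Let $\fP=\fP_i^{(1)}$, read from $V^2$ to $V^1$. The localization theorem gives
\begin{equation}\label{eqn:localization}
\mathrm{res}\circ[\fP]=\Bigl(\sum_C\frac{\eu(N_1)}{\eu(N_C)}\cap[C]\Bigr)\circ\mathrm{res}
\end{equation}
after inverting $u$. Here $C$ runs over the components of $\fP^A$, with normal bundles $N_C$, and $N_1$ is the normal bundle of the fixed component containing $p_1(C)$.

Let $n_1$ and $n_2$ be the values of $n$ on the fixed components containing $p_1(C)$ and $p_2(C)$. The leading coefficient of $\eu(N_1)$ is $(-1)^{n_1}$. By~\eqref{eqn:tangent}, the bundle $N_C$ has weights $\pm1$, and its part of weight $-1$ is $\sE((V^2)'',(V^1)')$. There are two cases.
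\begin{itemize}
\item If $C$ is the product of $\fP'$ with a diagonal, this part has rank $n_1$. The ratio in~\eqref{eqn:localization} has leading coefficient $1$.
\item If $C$ is the product of a diagonal with $\fP''$, this part has rank $n_2$. The ratio has leading coefficient $(-1)^{n_1-n_2}=(-1)^{(\mu',\alpha_i)}$.
\end{itemize}
Apply $\Res$ to~\eqref{eqn:localization}, take leading coefficients, and insert the signs from~\eqref{eqn:action}. We find that on $\cS^{\mu',\mu''}$,
\[
\gamma\,\Res(e_i)\,\gamma^{-1}=(-1)^{\sum_{j\to i}v''_j}\,e_i\otimes1+(-1)^{\sum_{j\to i}v'_j+(\mu',\alpha_i)}\,1\otimes e_i.
\]

Now multiply $\gamma$ by the operator that acts on $\cS^{\mu',\mu''}$ as $(-1)^s$, where
\[
s=\sum_{j\to k}v''_jv'_k+\sum_kw'_kv''_k.
\]
Since $(\mu',\alpha_i)\equiv w_i'+\sum_{j\sim i}v'_j\pmod2$, this removes both signs, for every $i$. So the modified isomorphism intertwines the two actions of $e_i$, and evidently also those of $h_i$. In a finite-dimensional $\K$-algebra, the third member of an $\mathfrak{sl}_2$-triple is determined by the other two. Hence the isomorphism commutes with $f_i$ over $\K$. As our objects are torsion-free, it commutes with $U_\Z$.
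\end{proof}

\subsection{Proof of Theorem~\ref{thm:tensor}}

By Lemma~\ref{lem:res-exact}, $\Res$ is an exact functor from $\cP(X,\F)$ to perverse sheaves. By Lemma~\ref{lem:coproduct} and Theorem~\ref{thm:main}(3), it takes values in $\cP(X'\times X'',\F)$. An exact $\F$-linear functor between module categories of finite-dimensional algebras has a left adjoint $\Ind$, and this adjoint preserves projective objects.

By Theorem~\ref{thm:main} for $G\times G$, the object $\cF=\Psi'(T')\boxtimes\Psi''(T'')$ is projective. So $\Ind(\cF)$ is projective, and Theorem~\ref{thm:main}(2) gives $\Ind(\cF)\cong\Psi(\Hom(\Ind(\cF),\cS))$. Finally, we have natural isomorphisms of $U_\Z$-modules
\[
\Hom(\Ind(\cF),\cS)\cong\Hom(\cF,\Res(\cS))\cong\Hom(\cF,\cS'\boxtimes\cS'')\cong T'\otimes T'',
\]
by adjunction, Lemma~\ref{lem:coproduct}, and Theorem~\ref{thm:main}(2) for $G\times G$. \qed

\end{document}
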